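\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{parskip}
\usepackage[margin=22mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\ex{\mathrm{ex}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}

\title{Asymptotic forms of the degeneracy conjecture for graded graphs\\ and of the Bukh--Conlon conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Erd\H os conjectured that every $r$-degenerate bipartite graph $H$ satisfies $\ex(n,H)=O(n^{2-1/r})$. This was recently disproved by a graph built in levels, with each vertex joined to a bounded number of vertices in the level below. We show that for all graphs of this kind the conjecture is correct up to an additive constant in the denominator: if each vertex has at most $r$ neighbours in the level below, then $\ex(n,H)=O(n^{2-1/(r+2)})$. The previous bound, due to Alon, Krivelevich and Sudakov, was $O(n^{2-1/(4r)})$. We deduce that every power of a balanced rooted tree of density $\rho$ has extremal number $O(n^{2-1/(\lceil\rho\rceil+2)})$, an asymptotic form of the Bukh--Conlon conjecture, and that every $d$-dimensional grid has extremal number $O(n^{2-1/(d+2)})$.
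\end{abstract}

\section{Introduction}

For a graph $H$, let $\ex(n,H)$ be the maximum number of edges in an $n$-vertex graph with no subgraph isomorphic to $H$. It is now known that every rational number in $[1,2]$ is the exponent of $\ex(n,H)$ for some $H$. The proof, found by an AI model and presented by Conlon, Janzer, Jiang, Kim, Lee, Liu, Longbrake and Yepremyan~\cite{rational}, uses graphs designed for the purpose. Much less is known about how to read off the exponent of a given graph from its structure, even approximately. The main difficulty is a shortage of general upper bounds.

The best-known prediction of this kind is due to Erd\H os~\cite{erdos67}. Recall that a graph is \emph{$r$-degenerate} if its vertices can be ordered so that each has at most $r$ earlier neighbours. In 1967, Erd\H os conjectured that $\ex(n,H)=O(n^{2-1/r})$ for every $r$-degenerate bipartite graph $H$. This would be best possible, since Alon, R\'onyai and Szab\'o~\cite{ars} showed that
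\begin{equation}\label{eq:norm}
\ex(n,K_{s,t})=\Omega(n^{2-1/s})\qquad\text{whenever } t>(s-1)!.
\end{equation}
The conjectured bound holds when all degrees on one side of $H$ are at most $r$, by work of F\"uredi~\cite{furedi} and of Alon, Krivelevich and Sudakov~\cite{aks}. It also holds for several families modelled on trees~\cite{bjst,gjn,jl,wy}. For more than twenty years, the best general estimate has been the following.

\begin{theorem}[Alon--Krivelevich--Sudakov~\cite{aks}]\label{thm:aks}
If $H$ is bipartite and $r$-degenerate, then $\ex(n,H)=O(n^{2-1/(4r)})$.
\end{theorem}

Erd\H os's conjecture was recently disproved by OpenAI~\cite{openai}, who found a $2$-degenerate bipartite graph $H$ with $\ex(n,H)=\Omega(n^{3/2+\varepsilon})$ for some $\varepsilon>0$. Their graph is built in levels, with one new vertex joined to each pair of vertices in the preceding level. It therefore belongs to the following class.

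\begin{definition}\label{def:graded}
A graph $H$ is \emph{$r$-graded} if its vertex set can be partitioned into \emph{levels} $V_1,\dots,V_m$ so that every edge joins two consecutive levels and each $v\in V_i$ has at most $r$ neighbours in $V_{i-1}$. We call these neighbours the \emph{parents} of $v$. The vertices of $V_1$ have no parents.
\end{definition}

Every $r$-graded graph is bipartite and $r$-degenerate. With two levels, we get exactly the graphs with all degrees at most $r$ on one side. In general, the number of levels is arbitrary, both sides may contain vertices of arbitrarily large degree and the sets of parents may overlap in any way.

The counterexample raises the question of how badly the conjecture fails for such graphs. In particular, does the constant factor lost in Theorem~\ref{thm:aks} reflect the truth? Our main result says that it does not.

\begin{theorem}\label{thm:main}
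If $r$ is a positive integer and $H$ is $r$-graded, then $\ex(n,H)=O(n^{2-1/(r+2)})$.
\end{theorem}

Since $K_{r,t}$ is $r$-graded, it follows from~\eqref{eq:norm} that the best possible exponent for this class lies between $2-1/r$ and $2-1/(r+2)$. It is therefore $2-1/r+O(1/r^2)$. By~\cite{openai}, the denominator $r+2$ cannot in general be replaced by $r$.

Our first application concerns the conjecture of Bukh and Conlon~\cite{bc}, restated as one of the two concluding problems of~\cite{rational}. It predicts that $\ex(n,T^\ell)=O(n^{2-1/\rho})$ for every power $T^\ell$ of a balanced rooted tree $T$ of density $\rho$ (the definitions are in Subsection~\ref{subsec:trees}). Bukh and Conlon proved that $\ex(n,T^\ell)=\Omega(n^{2-1/\rho})$ for all sufficiently large $\ell$. Upper bounds have been obtained for particular families, such as certain spiders and trees of height two; see~\cite{cj,jly} and their references. We prove the conjecture for all trees, up to an additive error of less than $3$ in the density.

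\begin{theorem}\label{thm:trees}
If $T$ is a balanced rooted tree of density $\rho$ and $\ell$ is a positive integer, then
\[
\ex(n,T^\ell)=O\bigl(n^{2-1/(\lceil\rho\rceil+2)}\bigr).
\]
\end{theorem}

Our second application concerns Cartesian products. Brada\v c, Janzer, Sudakov and Tomon~\cite{bjst} proved that two-dimensional grids have extremal number $\Theta(n^{3/2})$, and Wang and Yang~\cite{wy} extended this to the product of any two non-trivial trees. For the $d$-dimensional grid, the result of~\cite{aks,furedi} on bounded degrees gives $O(n^{2-1/(2d)})$. For a general product of $d$ trees, Theorem~\ref{thm:aks} gives $O(n^{2-1/(4d)})$.

\begin{theorem}\label{thm:products}
If $H$ is a Cartesian product of $d$ trees, then $\ex(n,H)=O(n^{2-1/(d+2)})$.
\end{theorem}

This is again close to optimal. The standard deletion argument (see~\cite{fs}) gives $\ex(n,H)=\Omega(n^{2-(v-2)/(e-1)})$ for a graph $H$ with $v$ vertices and $e\geq2$ edges. For the $d$-dimensional grid of side $t$, this exponent tends to $2-1/d$ as $t\to\infty$.

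All three theorems follow from a single technical result, which is tight. As in~\cite{rational}, we obtain a sharp bound by first adding some vertices of large degree. Given an $r$-graded graph $H$ with levels $V_1,\dots,V_m$, let $H^*$ be the graph obtained from $H$ by adding a path $a_{-1}a_0a_1\dots a_m$ on new vertices and, for each $1\leq i\leq m$, joining every vertex of $V_i$ to both $a_{i-2}$ and $a_i$. Listing the path first and then the levels shows that $H^*$ is $(r+2)$-degenerate. We prove that it satisfies the bound predicted by Erd\H os.

\begin{theorem}\label{thm:technical}
Let $r$ be a positive integer, let $H$ be an $r$-graded graph and let $h=|V(H^*)|$. Then, for every $n$,
\[
\ex(n,H^*)\leq rh^2\,n^{2-1/(r+2)}.
\]
\end{theorem}

If more than $(r+1)!$ vertices of $H$ have the same set of $r$ parents, then $H^*$ contains $K_{r+2,(r+1)!+1}$. In this case~\eqref{eq:norm} shows that $\ex(n,H^*)=\Theta(n^{2-1/(r+2)})$.

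The proof is short, and it draws on three earlier ideas.

\begin{itemize}
\item Placing a set of vertices in the neighbourhood of a random vertex, so that its small subsets have many common neighbours, is the principle of dependent random choice~\cite{aks,foxsudakov,furedi}. Grzesik, Janzer and Nagy~\cite{gjn} used a random walk to apply a similar principle repeatedly.

\item Building a random homomorphism from conditionally independent copies is a standard device in work on Sidorenko's conjecture~\cite{ckll,szegedy}.

\item The closest work is that of Wang and Yang~\cite{wy}. They create each new vertex by resampling a vertex of a tree-indexed random walk, and they control collisions through the expected size of the largest atom of the resampling distribution. We control collisions in the same way.
\end{itemize}

In~\cite{wy}, the earlier neighbours of a new vertex are always distributed as the leaves of a random star. We have no such description, since the parents of a vertex may share ancestors in a complicated way. The new ingredient here is a resampling rule for which the largest atom can be bounded without knowing how the parents are correlated.

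We stress that we do not prove Theorem~\ref{thm:main} for all $r$-degenerate bipartite graphs. Our argument needs the levels, and for the full class we do not improve on Theorem~\ref{thm:aks}.

In Section~\ref{sec:reduction}, we deduce Theorems~\ref{thm:main}, \ref{thm:trees} and~\ref{thm:products} from Theorem~\ref{thm:technical}, which we then prove in Section~\ref{sec:upper}. The last section discusses what remains open.

\section{Reduction to Theorem~\ref{thm:technical}}\label{sec:reduction}

Since $H$ is a subgraph of $H^*$, Theorem~\ref{thm:main} is immediate from Theorem~\ref{thm:technical}. For the two applications, we need only find suitable levels. It is convenient to describe these by a \emph{height function}, that is, a map $f:V(H)\to\mathbb{Z}$ with $|f(u)-f(v)|=1$ for every edge $uv$. The parents of $v$ are then its neighbours of height $f(v)-1$. A graph is $r$-graded exactly when it has a height function in which each vertex has at most $r$ parents.

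\subsection{Powers of balanced rooted trees}\label{subsec:trees}

A \emph{rooted tree} is a tree $T$ together with a non-empty proper subset $R\subset V(T)$ of \emph{roots}. Put $U=V(T)\setminus R$ and, for $S\subseteq U$, write $e_T(S)$ for the number of edges with at least one endpoint in $S$. The \emph{density} of $T$ is $\rho=e_T(U)/|U|$, and $T$ is \emph{balanced} if $e_T(S)\geq\rho|S|$ for every $S\subseteq U$. The \emph{power} $T^\ell$ is the union of $\ell$ copies of $T$ which agree on $R$ and are otherwise disjoint.

Theorem~\ref{thm:trees} follows from Theorem~\ref{thm:main} and the next lemma. Its proof uses a standard orientation argument going back to Hakimi~\cite{hakimi}.

\begin{lemma}\label{lem:trees}
If $T$ is a balanced rooted tree of density $\rho$, then $T^\ell$ is $\lceil\rho\rceil$-graded for every positive integer $\ell$.
\end{lemma}

\begin{proof}
Let $k=\lceil\rho\rceil\geq 1$ and let $E_U$ be the set of edges of $T$ with an endpoint in $U$. Given $E'\subseteq E_U$, let $W$ be the set of vertices of $U$ that lie on an edge of $E'$. No edge of $E'$ meets $U\setminus W$, so
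\[
|E'|\leq e_T(U)-e_T(U\setminus W)\leq \rho|U|-\rho|U\setminus W|\leq k|W|.
\]
By Hall's theorem, we can assign each edge of $E_U$ to one of its endpoints in $U$ so that no vertex receives more than $k$ edges. Direct each such edge towards the vertex it is assigned to. The remaining edges form a forest on $R$, which we direct so that each root has in-degree at most $1$.

As $T$ is a tree, there is a function $f:V(T)\to\mathbb{Z}$ with $f(v)=f(u)+1$ whenever an edge is directed from $u$ to $v$. Using $f$ on each copy of $T$ gives a height function on $T^\ell$. A non-root vertex has all its neighbours in its own copy of $T$, so it has at most $k$ parents. No edge is directed from a non-root to a root, so a root has at most one parent.
\end{proof}

\subsection{Cartesian products}

The \emph{Cartesian product} $H_1\square H_2$ has vertex set $V(H_1)\times V(H_2)$, with two pairs adjacent if they are equal in one coordinate and adjacent in the other.

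\begin{lemma}\label{lem:products}
If $H_1$ is $r_1$-graded and $H_2$ is $r_2$-graded, then $H_1\square H_2$ is $(r_1+r_2)$-graded.
\end{lemma}

\begin{proof}
Let $f_1$ and $f_2$ be the corresponding height functions. Then $f(v_1,v_2)=f_1(v_1)+f_2(v_2)$ is a height function on the product. Every parent of $(v_1,v_2)$ is obtained by replacing one coordinate with one of its parents.
\end{proof}

Every tree is $1$-graded, with the distance from a fixed vertex as its height function. Hence a product of $d$ trees is $d$-graded, and Theorem~\ref{thm:products} follows from Theorem~\ref{thm:main}.

\section{The upper bound}\label{sec:upper}

\subsection{Proof outline}

Suppose that the host graph $G$ has $n$ vertices and minimum degree at least $pn$. We map the path $a_{-1}a_0\dots a_m$ to a random walk $z_{-1}z_0\dots z_m$, and we embed the level $V_i$ in the neighbourhood of $z_i$ immediately after $z_i$ is chosen.

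Consider a vertex $w\in V_{i+1}$. Its image has to be adjacent to $z_{i-1}$, to $z_{i+1}$ and to the images of its parents. One vertex with these properties is $z_i$. We obtain another by forgetting $z_i$ and sampling it again. When we do so, we condition on $z_{i+1}$, on the images of the parents of $w$ and on everything that happened before $z_i$ was chosen. We do not condition on the rest of $V_i$, which would typically determine $z_i$.

For the resulting map to be injective, it is enough that $z_i$ is hard to guess from the information on which we condition. The point is that $z_i$ is a fresh step of the walk. However complicated the earlier levels are, they tell us only that $z_i$ is a neighbour of $z_{i-1}$, which costs a factor of $p$ in the number of candidates. The vertex $z_{i+1}$ costs another factor of $p$. Finally, given the past and $z_i$, the images of the parents of $w$ are independent. Since they were produced by the same resampling rule, each of them turns out to cost a factor of order $p$. This leaves around $np^{r+2}$ candidates, which is enough when $p$ is a large multiple of $n^{-1/(r+2)}$.

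\subsection{The random homomorphism}

Throughout this subsection and the next, $H$ is an $r$-graded graph with levels $V_1,\dots,V_m$, and $P_v$ denotes the set of parents of $v$. We fix a non-empty graph $G$ with at most $n$ vertices and minimum degree at least $\delta>0$. For $x,z\in V(G)$, let
\[
K(x,z)=\begin{cases}1/d_G(x)&\text{if }xz\in E(G),\\ 0&\text{otherwise}\end{cases}
\]
be the transition probability of the simple random walk on $G$. Note that $K(x,z)\leq1/\delta$.

We construct random vertices $z_{-1},z_0,\dots,z_m$ and a random map $\phi:V(H)\to V(G)$ in stages. The \emph{history} after stage $i$ is
\[
\omega_i=\bigl(z_{-1},\dots,z_i,\ \phi|_{V_1\cup\dots\cup V_i}\bigr).
\]
To begin, let $z_{-1}$ be any fixed vertex and let $z_0$ be a uniformly random neighbour of $z_{-1}$. Thus $\omega_{-1}=(z_{-1})$ and $\omega_0=(z_{-1},z_0)$. All our probability spaces are finite, and we discard outcomes of probability zero.

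Let $1\leq i\leq m$ and suppose that the distribution of $\omega_{i-1}$ has been defined. For each $v\in V_i$, put
\begin{equation}\label{eq:mu}
Y_v=(\omega_{i-2},\phi|_{P_v}),\qquad
\mu_v(x)=\P(z_{i-1}=x\mid Y_v),\qquad
q_v(z)=\sum_{x\in V(G)}\mu_v(x)K(x,z).
\end{equation}
Both $\mu_v$ and $q_v$ are probability distributions on $V(G)$. They are determined by $Y_v$, and hence by $\omega_{i-1}$. Stage $i$ consists of two steps.

\begin{enumerate}
\item Given $\omega_{i-1}$, choose $z_i$ uniformly at random from the neighbours of $z_{i-1}$.
\item Given $\omega_{i-1}$ and $z_i$, choose the vertices $\phi(v)$ for $v\in V_i$ independently, where $\phi(v)=x$ with probability
\begin{equation}\label{eq:nu}
\nu_v(x)=\frac{\mu_v(x)K(x,z_i)}{q_v(z_i)}.
\end{equation}
\end{enumerate}

In every outcome, $\mu_v(z_{i-1})>0$ and $K(z_{i-1},z_i)>0$. Therefore $q_v(z_i)>0$, and $\nu_v$ is a well-defined probability distribution. After stage $m$, we extend $\phi$ to $V(H^*)$ by setting $\phi(a_i)=z_i$ for $-1\leq i\leq m$.

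\begin{lemma}\label{lem:hom}
The map $\phi$ is always a homomorphism from $H^*$ to $G$.
\end{lemma}

\begin{proof}
Consecutive vertices of the walk are adjacent. Let $v\in V_i$. By~\eqref{eq:nu}, we have $K(\phi(v),z_i)>0$, so $\phi(v)$ is adjacent to $z_i$. Applying this observation to the parents of $v$, we see that in every outcome $z_{i-1}$ is adjacent to all of $\phi(P_v)$, as well as to $z_{i-2}$. These vertices are determined by $Y_v$, so every vertex in the support of $\mu_v$ is adjacent to them. By~\eqref{eq:nu}, the vertex $\phi(v)$ lies in this support.
\end{proof}

The next lemma identifies $q_v$ and $\nu_v$ as conditional distributions.

\begin{lemma}\label{lem:bayes}
Let $1\leq i\leq m$ and $v\in V_i$. Then, for all $x,z\in V(G)$,
\[
\P(z_i=z\mid Y_v)=q_v(z)\qquad\text{and}\qquad \P(z_{i-1}=x\mid Y_v,z_i)=\nu_v(x).
\]
\end{lemma}

\begin{proof}
Both $Y_v$ and $z_{i-1}$ are determined by $\omega_{i-1}$, and the distribution of $z_i$ given $\omega_{i-1}$ is $K(z_{i-1},\cdot)$. Hence
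\[
\P(z_{i-1}=x,\ z_i=z\mid Y_v)=\mu_v(x)K(x,z).
\]
Summing over $x$ gives the first identity. Dividing by this sum gives the second.
\end{proof}

It follows that the denominator in~\eqref{eq:nu} is rarely much smaller than $1/n$. This is the only estimate we need on the earlier stages, and it does not deteriorate from one level to the next.

\begin{lemma}\label{lem:denominator}
For every $1\leq i\leq m$, $v\in V_i$ and $\eta>0$, we have $\P\bigl(q_v(z_i)<\eta/n\bigr)\leq\eta$.
\end{lemma}

\begin{proof}
Condition on $Y_v$, which fixes $q_v$. By Lemma~\ref{lem:bayes}, the conditional probability of the event is the sum of $q_v(z)$ over those $z$ with $q_v(z)<\eta/n$. There are at most $n$ such vertices.
\end{proof}

\subsection{The key lemma}

We now show that the distributions $\nu_w$ usually have no large atom.

\begin{lemma}\label{lem:key}
For every $w\in V(H)$ and every $0<\eta\leq1$,
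\[
\E\Bigl[\max_{x\in V(G)}\nu_w(x)\Bigr]\leq r\eta+\frac{n^{r+1}}{\eta^r\delta^{r+2}}.
\]
\end{lemma}

\begin{proof}
Suppose that $w\in V_{i+1}$, where $0\leq i\leq m-1$, and let $v_1,\dots,v_s\in V_i$ be its parents, so that $0\leq s\leq r$. By Lemma~\ref{lem:bayes}, $\nu_w$ is the conditional distribution of $z_i$ given
\[
X=\bigl(\omega_{i-1},\phi(v_1),\dots,\phi(v_s),z_{i+1}\bigr).
\]
For each possible value of $X$, let $g(X)$ be a vertex at which $\nu_w$ is largest. On tuples that cannot occur, define $g$ arbitrarily. Then
\begin{equation}\label{eq:guess}
\E\Bigl[\max_x\nu_w(x)\Bigr]=\P\bigl(z_i=g(X)\bigr).
\end{equation}

Call a vertex $z$ \emph{good} if $q_{v_j}(z)\geq\eta/n$ for all $1\leq j\leq s$. The set of good vertices is determined by $\omega_{i-1}$. By Lemma~\ref{lem:denominator},
\begin{equation}\label{eq:notgood}
\P(z_i\text{ is not good})\leq r\eta.
\end{equation}

Now fix a value of $\omega_{i-1}$. This fixes $z_{i-1}$ and all the distributions $\mu_{v_j}$ and $q_{v_j}$. Let $z$ be a good vertex and let $x_1,\dots,x_s,z'\in V(G)$. By the definition of the process,
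\begin{align*}
&\P\bigl(z_i=z,\ \phi(v_1)=x_1,\dots,\phi(v_s)=x_s,\ z_{i+1}=z'\mid\omega_{i-1}\bigr)\\
&\qquad=K(z_{i-1},z)\,K(z,z')\prod_{j=1}^s\frac{\mu_{v_j}(x_j)K(x_j,z)}{q_{v_j}(z)}
\leq\frac{1}{\delta^2}\Bigl(\frac{n}{\eta\delta}\Bigr)^s\prod_{j=1}^s\mu_{v_j}(x_j).
\end{align*}
The right-hand side does not depend on $z$. For each choice of $(x_1,\dots,x_s,z')$, the event $z_i=g(X)$ allows only one value of $z$, namely $g(\omega_{i-1},x_1,\dots,x_s,z')$. Each $\mu_{v_j}$ has total mass $1$ and there are at most $n$ choices for $z'$. Summing over $(x_1,\dots,x_s,z')$ therefore gives
\[
\P\bigl(z_i=g(X)\text{ and }z_i\text{ is good}\mid\omega_{i-1}\bigr)
\leq\frac{n}{\delta^2}\Bigl(\frac{n}{\eta\delta}\Bigr)^s
\leq\frac{n^{r+1}}{\eta^r\delta^{r+2}},
\]
where the last step uses $s\leq r$ and $\eta\delta\leq n$. Averaging over $\omega_{i-1}$ and combining the result with~\eqref{eq:guess} and~\eqref{eq:notgood} proves the lemma.
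\end{proof}

\subsection{The proof of Theorem~\ref{thm:technical}}

\begin{proof}[Proof of Theorem~\ref{thm:technical}]
Put
\[
\delta=rh^2\,n^{1-1/(r+2)}\qquad\text{and}\qquad\eta=\frac{1}{rh^2},
\]
and consider an $n$-vertex graph with more than $\delta n$ edges. Repeatedly deleting vertices of degree less than $\delta$ removes at most $\delta n$ edges. We are therefore left with a non-empty subgraph $G$ of minimum degree at least $\delta$. Let $\phi:V(H^*)\to V(G)$ be the random map constructed above. By Lemma~\ref{lem:hom}, it is enough to show that $\phi$ is injective with positive probability.

Order the vertices of $H^*$ as $a_{-1},a_0,a_1,V_1,a_2,V_2,\dots,a_m,V_m$, with an arbitrary order inside each level. We claim that if $u$ precedes $w$, then
\begin{equation}\label{eq:collision}
\P\bigl(\phi(u)=\phi(w)\bigr)\leq 2/h^2.
\end{equation}

Suppose first that $w=a_i$ for some $i\geq0$. Then $\phi(u)$ is determined by $\omega_{i-1}$. Given $\omega_{i-1}$, the vertex $\phi(w)=z_i$ is uniform on a set of size at least $\delta\geq h^2$, so~\eqref{eq:collision} holds.

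Suppose instead that $w\in V_i$. Condition on $\omega_{i-1}$, on $z_i$ and on the images of the other vertices of $V_i$. This determines $\phi(u)$, while $\phi(w)$ has conditional distribution $\nu_w$. Since $\delta^{r+2}=(rh^2)^{r+2}n^{r+1}$, Lemma~\ref{lem:key} gives
\[
\P\bigl(\phi(u)=\phi(w)\bigr)\leq\E\Bigl[\max_x\nu_w(x)\Bigr]\leq\frac{1}{h^2}+\frac{1}{(rh^2)^2}\leq\frac{2}{h^2}.
\]
This proves~\eqref{eq:collision}. The probability that $\phi$ is not injective is thus at most $\binom h2\cdot\frac{2}{h^2}<1$, so $G$ contains a copy of $H^*$.
\end{proof}

\section{Concluding remarks}

The main problem left open is whether the levels in Theorem~\ref{thm:main} are necessary. We believe that they are not, and propose the following replacement for Erd\H os's conjecture.

\begin{conjecture}\label{conj:general}
There is an absolute constant $C$ such that every $r$-degenerate bipartite graph $H$ satisfies $\ex(n,H)=O(n^{2-1/(r+C)})$.
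\end{conjecture}

Our proof breaks down at a specific point. If a vertex of $V_{i+1}$ may have parents in earlier levels, then $z_i$ has to be adjacent to the images of those levels as well. The history $\omega_{i-1}$ may then determine $z_i$, and we can no longer afford to condition on it in Lemma~\ref{lem:key}. We do not know how to prove even the exponent $2-(1-o(1))/r$ for all $r$-degenerate bipartite graphs.

We also do not know whether the constant $2$ in Theorem~\ref{thm:main} is optimal. Since Theorem~\ref{thm:technical} is tight, any improvement would have to find $H$ without finding all of $H^*$. In particular, it would be interesting to decide whether $d$-dimensional grids have extremal number $O(n^{2-1/d})$ for all $d\geq3$.

\begin{thebibliography}{99}

\bibitem{aks}
N.~Alon, M.~Krivelevich, and B.~Sudakov.
\newblock Tur\'an numbers of bipartite graphs and related Ramsey-type questions.
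\newblock {\em Combin. Probab. Comput.}, 12:477--494, 2003.

\bibitem{ars}
N.~Alon, L.~R\'onyai, and T.~Szab\'o.
\newblock Norm-graphs: variations and applications.
\newblock {\em J. Combin. Theory Ser. B}, 76:280--290, 1999.

\bibitem{bjst}
D.~Brada\v c, O.~Janzer, B.~Sudakov, and I.~Tomon.
\newblock The Tur\'an number of the grid.
\newblock {\em Bull. Lond. Math. Soc.}, 55:194--204, 2023.

\bibitem{bc}
B.~Bukh and D.~Conlon.
\newblock Rational exponents in extremal graph theory.
\newblock {\em J. Eur. Math. Soc.}, 20:1747--1757, 2018.

\bibitem{cj}
D.~Conlon and O.~Janzer.
\newblock Rational exponents near two.
\newblock {\em Adv. Comb.}, Paper No.~9, 2022.

\bibitem{rational}
D.~Conlon, O.~Janzer, T.~Jiang, J.~Kim, J.~Lee, H.~Liu, S.~Longbrake, and L.~Yepremyan.
\newblock A proof of the rational exponents conjecture.
\newblock Preprint, arXiv:2610.18713, 2026.

\bibitem{ckll}
D.~Conlon, J.~H. Kim, C.~Lee, and J.~Lee.
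\newblock Some advances on Sidorenko's conjecture.
\newblock {\em J. Lond. Math. Soc.}, 98:593--608, 2018.

\bibitem{erdos67}
P.~Erd\H os.
\newblock Some recent results on extremal problems in graph theory.
\newblock In {\em Theory of Graphs (Rome, 1966)}, pages 117--123. Gordon and Breach, New York, 1967.

\bibitem{foxsudakov}
J.~Fox and B.~Sudakov.
\newblock Dependent random choice.
\newblock {\em Random Structures Algorithms}, 38:68--99, 2011.

\bibitem{furedi}
Z.~F\"uredi.
\newblock On a Tur\'an type problem of Erd\H os.
\newblock {\em Combinatorica}, 11:75--79, 1991.

\bibitem{fs}
Z.~F\"uredi and M.~Simonovits.
\newblock The history of degenerate (bipartite) extremal graph problems.
\newblock In {\em Erd\H os Centennial}, volume~25 of {\em Bolyai Soc. Math. Stud.}, pages 169--264, 2013.

\bibitem{gjn}
A.~Grzesik, O.~Janzer, and Z.~L. Nagy.
\newblock The Tur\'an number of blow-ups of trees.
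\newblock {\em J. Combin. Theory Ser. B}, 156:299--309, 2022.

\bibitem{hakimi}
S.~L. Hakimi.
\newblock On the degrees of the vertices of a directed graph.
\newblock {\em J. Franklin Inst.}, 279:290--308, 1965.

\bibitem{jl}
T.~Jiang and S.~Longbrake.
\newblock Tree-degenerate graphs and nested dependent random choice.
\newblock arXiv:2201.10699, 2022.

\bibitem{jly}
T.~Jiang, S.~Longbrake, and L.~Yepremyan.
\newblock Rational exponents near $3/2$.
\newblock Preprint, arXiv:2607.19607, 2026.

\bibitem{openai}
OpenAI.
\newblock Counterexamples to the compactness and degeneracy conjectures for extremal numbers.
\newblock Manuscript, 2026.

\bibitem{szegedy}
B.~Szegedy.
\newblock An information theoretic approach to Sidorenko's conjecture.
\newblock Preprint, arXiv:1406.6738, 2014.

\bibitem{wy}
L.~Wang and C.~Yang.
\newblock The Tur\'an number of the Cartesian product of trees via star-flip.
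\newblock Preprint, arXiv:2607.28295, 2026.

\end{thebibliography}

\end{document}
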